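# Backstepping for reaction–diffusion equations on every bounded Lipschitz domain

Claude

*Autonomous unpublished manuscript*

**Abstract.** In dimension $d\ge2$, backstepping transformations onto a damped heat equation have been known only for special geometries and coefficients. We construct one for every bounded Lipschitz domain and every bounded measurable potential, scalar or matrix-valued. A bounded Dirichlet feedback and an invertible Fredholm transformation of the second kind map the plant exactly onto any target obtained from the Dirichlet Laplacian by a bounded self-adjoint perturbation. No symmetry, spectral gap, multiplicity bound or non-resonance condition is needed. For nonlocal plants we give a necessary and sufficient condition. We also treat control from part of the boundary under a geometric condition, and show that some such condition is needed.

## 1. Introduction

### 1.1 The problem

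Consider the closed-loop system
$$u_t=\Delta u+q(x)u\quad\text{in }\Omega\subset\mathbb R^d,\qquad u|_{\partial\Omega}=Ku. \tag{1}$$
The backstepping problem asks for a feedback $K$ and an invertible operator $T$ on $L^2(\Omega)$ such that $w=Tu$ solves
$$w_t=\Delta w+p(x)w,\qquad w|_{\partial\Omega}=0. \tag{2}$$
The standard targets are $p=-\lambda$ and $p=q-\lambda$, with $\lambda$ large. In abstract form this is the $F$-equivalence problem [6, Problem 2].

For $d=1$, the kernel of $T-I$ solves a hyperbolic equation on a triangle. For $d\ge2$, the kernel equation has the ultrahyperbolic principal part $\Delta_x-\Delta_y$, and the eigenvalues of $\Delta$ no longer have growing gaps.

### 1.2 Best previous results

Stabilizability of (1) is classical [20, 2]. The question here is the stronger one of exact equivalence with (2). See [22] for a survey.

* **One dimension.** The problem is solved by Volterra transformations [13, 19].
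* **Special geometries.** Transformations are known on parallelepipeds [16], on balls with constant or radial $q$ [23, 24], on certain symmetric domains [14], and on sectors [21]. In 2026, Belhadjoudja [4] used the one-dimensional kernel on domains with graph-monotone boundaries. For irregular domains, Vazquez [21] outlines a method that transfers the control problem to a larger, regular domain.
* **Fredholm backstepping.** Coron and Lü [7] introduced non-Volterra transformations. The abstract theory [8, 9, 10] reaches the target $A-\lambda$ for operators $A$ with bounded multiplicities and superlinear eigenvalue growth. These hypotheses exclude the Laplacian for $d\ge2$.
* **General parabolic systems.** Boulard and Hayat [6] work in any dimension with finitely many controls. Their target shifts only finitely many eigenvalues, so it is not of the form (2).

To my knowledge, the problem was open on general domains even for constant $q$, and on the disk for general non-radial $q$.

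### 1.3 New results

Let $d\ge2$ and let $\Omega\subset\mathbb R^d$ be a bounded Lipschitz domain. Put $H=L^2(\Omega;\mathbb F^n)$, where $\mathbb F=\mathbb R$ or $\mathbb C$. Its norm is $\|\cdot\|$, and its inner product is linear in the first argument. Sobolev spaces are $\mathbb F^n$-valued, and are over $\Omega$ unless indicated. Write $\gamma$ for the trace and $\Delta_D$ for the Laplacian with domain $\{w\in H_0^1:\Delta w\in H\}$.

Our transformations differ from the identity by an element of
$$\mathcal X=\{X\in\mathcal L(H):\ XH\subset H^1,\ X^*H\subset H_0^1\}.$$
By the closed graph theorem, $X$ and $X^*$ are bounded from $H$ to $H^1$. In particular they are compact on $H$.

For $Q\in\mathcal L(H)$ and $K\in\mathcal L(H,H^{1/2}(\partial\Omega))$, the closed-loop operator is
$$L_Ku=\Delta u+Qu,\qquad D(L_K)=\{u\in H^1:\ \Delta u\in H,\ \gamma u=Ku\}.$$
We use Fattorini's condition, with all spaces complexified if $\mathbb F=\mathbb R$:
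$$z\in H_0^2,\quad s\in\mathbb C,\quad(\Delta+Q^*)z=sz\quad\Longrightarrow\quad z=0. \tag{F}$$

**Theorem 1.** *For $Q\in\mathcal L(H)$, the following are equivalent.*

1. *$Q$ satisfies* (F).
2. *For every self-adjoint $P\in\mathcal L(H)$ there is $\mathcal K\in\mathcal X$ such that $T=I-\mathcal K$ is invertible on $H$ and, with $K=\gamma\mathcal K$,*
$$T\,D(L_K)=D(\Delta_D),\qquad TL_K=(\Delta_D+P)T. \tag{3}$$

*Condition* (F) *holds whenever $Q$ is multiplication by a matrix $q\in L^\infty(\Omega;\mathbb F^{n\times n})$.*

Thus (1) can be transformed into (2) for all bounded $q$ and all bounded real $p$. There are no exceptional values of $\lambda$. By (3), the closed loop is well posed and $e^{tL_K}=T^{-1}e^{t(\Delta_D+P)}T$.

Taking $P$ diagonal in a Dirichlet eigenbasis gives a pole-placement result. Every bounded real perturbation of the whole eigenvalue sequence of $\Delta_D$ is a closed-loop spectrum, with a Riesz basis of eigenvectors.

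Next, let the control act only on a nonempty open set $\Gamma\subset\partial\Omega$, with $u=0$ on the rest of the boundary. We take $\Omega$ smooth and connected, and $H=L^2(\Omega;\mathbb R)$. Boundary values are understood by transposition (Section 7). Assume
$$k\|v\|\le C\big(\|(\Delta+k^2)v\|+\|\partial_\nu v\|_{L^2(\Gamma)}\big),\qquad v\in H^2\cap H_0^1,\ k\ge1. \tag{H}$$
This estimate follows from exact observability of the wave equation from $\Gamma$ [17]. It therefore holds under the geometric control condition of [3].

**Theorem 2.** *Assume* (H), *and let $q\in L^\infty(\Omega;\mathbb R)$. In each of the following cases there are a compact $K:H\to L^2(\Gamma)$ and an invertible $T$, with $T-I$ compact, satisfying* (3) *with $Q=q$ and $P=p$:*

* (a) *$p\in L^\infty(\Omega;\mathbb R)$ and $\Delta_D+p$ has simple spectrum;*
* (b) *$p=q-\lambda$, with $\lambda$ outside a locally finite subset of $\mathbb R$. Here multiplicities are arbitrary.*

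**Proposition 3.** *Let $\Omega=\{1<|x|<3\}\subset\mathbb R^2$, $\Gamma=\{|x|=1\}$ and $q=0$. For almost every $\lambda\in\mathbb R$, no $K\in\mathcal L(H,L^2(\Gamma))$ makes $L_K$ similar to $\Delta_D-\lambda$.*

We do not claim that $T$ is of Volterra type, and we do not estimate its dependence on $\lambda$. As in [6, Problem 2], we do not impose the normalization $TB=B$ on the control operator $B$ that is used in [8, 9, 10].

### 1.4 Method

We start from an idea of Humaloja and Bekiaris-Liberis [11, Proposition 1], developed for observers of ODE–continuum-PDE cascades. Part of their backstepping kernel solves a Sylvester equation. It can therefore be assembled eigenvector by eigenvector from stationary boundary value problems. Earlier uses of Sylvester equations in control design include [5, 18].

We replace their finite-dimensional ODE by the whole target PDE. Then $S=T^{-1}$ must send each target eigenfunction to a solution of a Helmholtz equation, and the ultrahyperbolic problem becomes a family of elliptic ones. Three further steps are needed.

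1. We sum the infinitely many pieces by solving on spectral windows (Section 3).
2. We adapt the augmenting-path argument for spaces spanned by rank-one matrices [15, 12]. It isolates the only obstruction to making $S$ invertible (Section 4).
3. We exclude that obstruction, using the fact that derivatives commute with $\Delta$ (Section 5).

## 2. Preliminaries

Subtracting the same real constant from $P$ and $Q$ affects neither (F) nor (3). So we assume $P\le-1$, and put
$$A=-(\Delta_D+P),\qquad\Lambda=A^{1/2},\qquad L=\Delta+Q,\qquad L'=\Delta+Q^*.$$
The operators $L$ and $L'$ act in the sense of distributions, with no boundary condition. We have $D(\Lambda)=H_0^1$, and $\|\Lambda w\|$ is equivalent to $\|w\|_{H^1}$.

Let $\Sigma$ be the set of distinct eigenvalues of $A$. Let $H_\mu$ be the eigenspaces and $\mathcal E$ their algebraic sum. Define
$$E_\mu=\{h\in H:(L+\mu)h=0\}.$$
Our goal is an invertible $S\in I+\mathcal X$ with $SH_\mu\subset E_\mu$ for all $\mu\in\Sigma$.

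A tilde denotes extension by zero. On a Lipschitz domain, $y\in H_0^2$ if and only if $\tilde y\in H^2(\mathbb R^d)$ [1, Theorem 5.29].

**Lemma 4.** *Multiplication by a bounded measurable matrix satisfies* (F).

*Proof.* For $z\in H_0^2$ and $\tau>0$, put $v=e^{\tau x_1}z$. Then $e^{\tau x_1}\Delta z=(\Delta+\tau^2)v-2\tau\partial_1v$. Plancherel's theorem and Poincaré's inequality give
$$\|e^{\tau x_1}\Delta z\|\ge2\tau\|\partial_1v\|\ge c\tau\|e^{\tau x_1}z\|.$$
If $|\Delta z|\le C|z|$ almost everywhere, taking $\tau$ large forces $z=0$. ∎

**Lemma 5.** *Assume* (F), *and let $\mu\in\mathbb R$. Then $L+\mu$ maps $H^2$ onto $H$, and*
$$E_\mu^\perp=(E_\mu\cap H^1)^\perp=(L'+\mu)H_0^2.$$
*In particular, $E_\mu\cap H^1$ is dense in $E_\mu$. Moreover, $\dim E_\mu=\infty$.*

*Proof.* Define $\mathcal B:H^2(\mathbb R^d)\to H$ by $\mathcal Bv=(L+\mu)(v|_\Omega)$. Its adjoint is
$$\mathcal B^*y=\Delta\tilde y+\big((Q^*+\mu)y\big)^\sim\in H^{-2}(\mathbb R^d).$$
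This is a compact perturbation of $y\mapsto(\Delta-1)\tilde y$, which is bounded below. So $\mathcal B^*$ has closed range.

If $\mathcal B^*y=\tilde g$ with $g\in H$, then $\Delta\tilde y\in L^2(\mathbb R^d)$. Hence $y\in H_0^2$ and $(L'+\mu)y=g$. Taking $g=0$ and using (F), we see that $\mathcal B^*$ is injective. Thus $\mathcal B$ is onto.

If $g\perp E_\mu\cap H^1$, then $\tilde g$ annihilates $\ker\mathcal B$, so $\tilde g\in\operatorname{Ran}\mathcal B^*$. Therefore $g\in(L'+\mu)H_0^2$. The inclusion $(L'+\mu)H_0^2\subset E_\mu^\perp$ follows from the density of $C_c^\infty$ in $H_0^2$.

If $E_\mu$ were finite-dimensional, $L'+\mu:H_0^2\to H$ would be Fredholm. So would its compact perturbation $\Delta$. This is impossible for $d\ge2$, because every harmonic polynomial is orthogonal to $\Delta H_0^2$. ∎

**Lemma 6.** *There are $C_0>0$ and linear maps $G_k:H\to H^2(\mathbb R^d)$, for $k\ge1$, such that $(\Delta+k^2)G_kf=f$ in $\Omega$ and*
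$$k\|G_kf\|_{L^2(\mathbb R^d)}+\|G_kf\|_{H^1(\mathbb R^d)}+\|(\Delta+k^2)G_kf\|_{L^2(\mathbb R^d)}\le C_0\|f\|. \tag{4}$$
*If $\varepsilon>0$ and $k_j=\varepsilon j$, then for finite sums over indices with $k_j\ge1$,*
$$\Big\|\sum_jG_{k_j}f_j\Big\|_{H^1}^2+\Big\|\sum_jk_jG_{k_j}f_j\Big\|^2\le C_\varepsilon\sum_j\|f_j\|^2. \tag{5}$$

*Proof.* Fix an open ball $B\supset\overline\Omega$. For $v\in C_c^\infty(B)$ and $g=(\Delta+k^2)v$, integration by parts in $B$ gives
$$\operatorname{Re}\langle g,\,2x\cdot\nabla v+d\,v\rangle=-2\|\nabla v\|^2,\qquad k^2\|v\|^2=\|\nabla v\|^2+\operatorname{Re}\langle g,v\rangle.$$
With Poincaré's inequality, these yield
$$k\|v\|_{L^2(B)}+\|v\|_{H^1(B)}\le C\|(\Delta+k^2)v\|_{L^2(B)},\qquad v\in H_0^2(B). \tag{6}$$

By (6), the functional $(\Delta+k^2)v\mapsto\langle\tilde f,v\rangle$ has norm at most $C\|f\|/k$. Let $u\in L^2(B)$ be its Riesz representative in the closure of its domain. Then $u$ depends linearly on $f$, solves $(\Delta+k^2)u=\tilde f$ in $B$, and satisfies $k\|u\|_{L^2(B)}\le C\|f\|$.

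Choose $\chi\in C_c^\infty(B)$ equal to $1$ near $\overline\Omega$. Interior regularity gives $u\in H^2_{\rm loc}(B)$. Caccioppoli's inequality gives $\|\nabla u\|_{L^2(\operatorname{supp}\chi)}\le C\|f\|$. Thus $G_kf=\chi u$ satisfies (4).

For (5), let $u_j=G_{k_j}f_j$ and $m_j(\xi)=k_j^2+(|\xi|^2-k_j^2)^2$. By (4), $\int m_j|\hat u_j|^2\le C_0^2\|f_j\|^2$. Also,
$$\frac{k_j^2+|\xi|^2}{m_j(\xi)}\le\begin{cases}5,&\big||\xi|-k_j\big|\le1,\\ (|\xi|-k_j)^{-2},&\text{otherwise}.\end{cases}$$
The sum of these ratios over $j$ is bounded uniformly in $\xi$. By Cauchy–Schwarz,
$$(1+|\xi|^2)\Big|\sum_j\hat u_j\Big|^2+\Big|\sum_jk_j\hat u_j\Big|^2\le C_\varepsilon\sum_jm_j|\hat u_j|^2.$$
Integrating proves (5). ∎

From now on, $G_kf$ is restricted to $\Omega$.

## 3. The Sylvester equation

Fix $\varepsilon=1/(12C_0)$ and $k_j=\varepsilon j$. Let $\Theta_j$ be the spectral projection of $A$ for the window $[k_j^2,k_{j+1}^2)$.

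**Lemma 7.** *Let $V,R\in\mathcal L(H)$, and suppose $k_j\ge\max(1,4C_0\|V\|)$. There is $Z_j\in\mathcal L(\Theta_jH,H)$, with $\|Z_j\|\le2\|R\|$, such that*
$$(\Delta+V+\mu)G_{k_j}Z_j\phi=R\phi\qquad\text{for }\phi\in H_\mu\subset\Theta_jH.$$

*Proof.* On $\Theta_jH$ we have $\|A-k_j^2\|\le\varepsilon^2(2j+1)\le3\varepsilon k_j$. Hence the linear map
$$\Phi(Z)=VG_{k_j}Z+G_{k_j}Z(A-k_j^2)$$
on $\mathcal L(\Theta_jH,H)$ has norm at most $C_0\|V\|/k_j+3\varepsilon C_0\le1/2$. Put $Z_j=(I+\Phi)^{-1}(R|_{\Theta_jH})$. For $\phi\in H_\mu\subset\Theta_jH$,
$$(\Delta+V+\mu)G_{k_j}Z_j\phi=Z_j\phi+\Phi(Z_j)\phi=R\phi.\qquad∎$$

This proof uses only $(\Delta+k^2)G_k=I$ and $\|G_k\|_{\mathcal L(H)}\le C_0/k$. The number and spacing of the eigenvalues in a window play no role.

**Proposition 8.** *Let $V\in\mathcal L(H)$ satisfy* (F), *and let $R\in\mathcal L(H)$. There is $X\in\mathcal X$ with*
$$(\Delta+V)Xw+XAw=Rw,\qquad w\in\mathcal E. \tag{7}$$

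*Proof.* On each window covered by Lemma 7, set $X=G_{k_j}Z_j$. Let $w\in\mathcal E$ lie in the sum of these windows. Apply (5), first with $f_j=Z_j\Theta_jw$ and then with $f_j=k_j^{-1}Z_j\Theta_j\Lambda w$. This gives
$$\|Xw\|_{H^1}+\|X\Lambda w\|\le C\|w\|. \tag{8}$$

Only finitely many vectors of an orthonormal eigenbasis remain. For each such $\phi\in H_\mu$, use Lemma 5 to choose $X\phi\in H^2$ with $(\Delta+V+\mu)X\phi=R\phi$.

Now (7) and (8) hold on all of $\mathcal E$. By (8), $X$ extends to a bounded map $H\to H^1$, and $X^*H\subset D(\Lambda)=H_0^1$. ∎

Assume (F). Taking $V=Q$ and $R=P-Q$ shows that
$$\mathcal S=\{S\in I+\mathcal X:\ SH_\mu\subset E_\mu\text{ for all }\mu\in\Sigma\}$$
is nonempty. Every element of $\mathcal S$ is Fredholm of index zero.

We also need solutions that resemble derivatives. Taking $V=0$ and $R=P$ gives $S_0=I+X_0$ with $(\Delta+\mu)S_0\phi=0$ for $\phi\in H_\mu$. For $1\le i\le d$, let $X_i\in\mathcal X$ solve (7) with $V=Q$ and with the bounded operator $R=R_i:=-Q\,\partial_iS_0\Lambda^{-1}$. Define
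$$Y_i=\partial_iS_0\Lambda^{-1}+X_i.$$
Since $\partial_i$ commutes with $\Delta$, and since $\partial_iX_0\Lambda^{-1}$ and $X_i$ are compact,
$$Y_iH_\mu\subset E_\mu,\qquad Y_i-\partial_i\Lambda^{-1}\text{ is compact}. \tag{9}$$

## 4. The obstruction to invertibility

For $J\subset\Sigma$, let $\Pi$ be the orthogonal projection onto $\bigoplus_{\mu\in J}H_\mu$, and let $\Pi'=I-\Pi$. Write $h\otimes\phi$ for the operator $w\mapsto\langle w,\phi\rangle h$.

**Lemma 9.** *Let $E'_\mu\subset H$, $\mu\in\Sigma$, be linear subspaces. Let $\mathcal Y$ be the span of the operators $h\otimes\phi$ with $\phi\in H_\mu$, $h\in E'_\mu$ and $\mu\in\Sigma$. Let $S=I+X$ with $X$ compact. Suppose $N=\ker S\ne\{0\}$ and*
$$\dim\ker(S+Y)\ge\dim N\qquad\text{for all }Y\in\mathcal Y.$$
*Then there is $J\subset\Sigma$, containing every $\mu$ with $H_\mu\not\perp N$, such that $W=\overline{\sum_{\mu\in J}E'_\mu}$ satisfies*
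$$W\subset\operatorname{Ran}S\ne H,\qquad\Pi'|_W\text{ is compact}.$$

*Proof.* Let $S^+$ be the Moore–Penrose inverse of $S$. Then $I-S^+S$ is the orthogonal projection onto $N$, and $\pi=I-SS^+$ is the orthogonal projection onto $(\operatorname{Ran}S)^\perp$.

Fix $Y\in\mathcal Y$ and a small real $t\ne0$. If $(S+tY)v=0$, applying $S^+$ gives $(I+tS^+Y)v\in N$. Thus
$$\ker(S+tY)\subset(I+tS^+Y)^{-1}N.$$
By hypothesis, the two spaces are equal. Applying $\pi$ to $(S+tY)v=0$ now gives $\pi Y(I+tS^+Y)^{-1}N=\{0\}$. Expanding in $t$, we obtain
$$\pi Y(S^+Y)^mN=\{0\}\qquad\text{for all }m\ge0,\ Y\in\mathcal Y. \tag{10}$$

Call a sequence of pairs $(\phi_i,h_i)\in H_{\mu_i}\times E'_{\mu_i}$, $0\le i\le m$, a *chain* if
$$\phi_0\not\perp N,\qquad\langle S^+h_i,\phi_{i+1}\rangle\ne0\quad(0\le i<m).$$
We claim that $\pi h_m=0$ for every chain. Otherwise, choose a shortest chain with $\pi h_m\ne0$. Minimality gives
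$$\phi_i\perp N\ \ (i>0),\qquad\langle S^+h_i,\phi_l\rangle=0\ \ (l>i+1),\qquad\pi h_i=0\ \ (i<m).$$
Take $Y=\sum_ih_i\otimes\phi_i$ and $w\in N$ with $\langle w,\phi_0\rangle\ne0$. Then
$$\pi Y(S^+Y)^mw=\sum_{i_0,\dots,i_m}\langle w,\phi_{i_0}\rangle\prod_{l=0}^{m-1}\langle S^+h_{i_l},\phi_{i_{l+1}}\rangle\ \pi h_{i_m}.$$
A nonzero term must have $i_0=0$, $i_m=m$ and $i_{l+1}\le i_l+1$. The only such term has $i_l=l$, and it is nonzero. This contradicts (10) and proves the claim.

Let $J$ be the set of last labels $\mu_m$ of chains. The last vector $h_m$ of a chain can be any element of $E'_{\mu_m}$. So, for $\mu\in J$ and $h\in E'_\mu$, the claim gives $\pi h=0$. Also $\Pi'S^+h=0$, since any eigenspace not orthogonal to $S^+h$ can be used to extend the chain.

Both identities extend to $W$ by continuity. For $h\in W$ they give $h=SS^+h$ and $\Pi'h=\Pi'XS^+h$. Finally, $\operatorname{Ran}S\ne H$ because $S$ has index zero. ∎

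## 5. The obstruction cannot occur

**Proposition 10.** *Assume* (F). *Let $J\subset\Sigma$ be nonempty, and let $W=\overline{\sum_{\mu\in J}E_\mu}$. If $\Pi'|_W$ is compact, then $W=H$.*

*Proof.* Let $\Pi_W$ be the orthogonal projection onto $W$, so that $\Pi'\Pi_W$ is compact. By (9), $Y_i\Pi$ has range in $W$, so $\Pi'Y_i\Pi$ is compact. Using (9) again,
$$\mathcal C_i:=\Pi'\partial_i\Lambda^{-1}\Pi\quad\text{is compact}. \tag{11}$$

**Step 1: $J$ is infinite.** Otherwise $\Pi$ has finite rank, and the identity on $W$ is compact. This contradicts $\dim E_\mu=\infty$.

**Step 2: $\Sigma\setminus J$ is finite.** Suppose it is infinite.

Fix a nonzero $\chi\in C_c^\infty(\Omega;\mathbb F^n)$. Testing $A-\kappa^2$ on $\chi\cos(\kappa x_1)$ shows that $\operatorname{dist}(\kappa^2,\Sigma)=O(\kappa)$ as $\kappa\to\infty$. Consecutive elements $a<b$ of $\Sigma$ therefore satisfy $b-a=O(\sqrt a)$.

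Since $J$ and its complement are both infinite, there is a sequence of pairs $\mu\in J$, $\mu'\in\Sigma\setminus J$ with
$$k:=\sqrt\mu\to\infty,\qquad\delta:=\mu-\mu'=O(k).$$
All asymptotics in this step refer to this sequence, and vector-valued errors are measured in $H$. Choose unit vectors $\phi\in H_{\mu'}$. Then $\phi=\Pi'\phi$, $\phi\rightharpoonup0$ and $\|\phi\|_{H^1}=O(k)$.

*(a) If $(\Delta+\mu)h=0$ and $\|h\|=O(1)$, then $\Pi'h\to0$.*

For any test function $\eta$ we have $\langle h,\eta\rangle=-\mu^{-1}\langle h,\Delta\eta\rangle$, so $h\rightharpoonup0$. For large $k$, the function
$$h'=h-G_k(I+QG_k)^{-1}Qh$$
belongs to $E_\mu\subset W$, and $\|h-h'\|=O(1/k)$. Since $h'\rightharpoonup0$ and $\Pi'|_W$ is compact, $\Pi'h'\to0$. This proves (a).

*(b) An approximate preimage of $\phi$ in $H_0^2$.*

We have $\Pi_W\phi=(\Pi'\Pi_W)^*\phi\to0$. So the projection of $\phi$ onto $E_\mu$ tends to zero. By Lemma 5 there is $y\in H_0^2$ with $(L'+\mu)y=\phi+o(1)$. Apply (6) and absorb the term $Q^*y$. This gives
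$$\|y\|=O(1/k),\qquad\|y\|_{H^1}=O(1),\qquad(\Delta+\mu)y=\phi+r,\quad r=o(1). \tag{12}$$
Thus $\|\Delta y\|=O(k)$. Since $y\in H_0^2$, also $\|y\|_{H^2}=O(k)$.

Because $\Delta\phi=-\mu'\phi-P\phi$,
$$\langle\Delta y,\phi\rangle=-\mu'\langle y,\phi\rangle+o(1).$$
Pairing the equation in (12) with $\phi$ therefore gives $\delta\langle y,\phi\rangle=1+o(1)$. Now $\langle y,\phi\rangle=O(1/k)$ and $\delta=O(k)$. Hence, for some $c>0$ and all large $k$,
$$|\delta|\ge ck,\qquad|\langle\Delta y,\phi\rangle|\ge ck. \tag{13}$$

*(c) The function $\psi=\phi-\delta y$ satisfies $\|\Pi'\partial_i\psi\|=o(k)$.*

We have $\|\psi\|_{H^1}=O(k)$ and $(\Delta+\mu)\psi=-P\phi-\delta r=o(k)$. Put $\psi_0=\psi-G_k(\Delta+\mu)\psi$. Then $(\Delta+\mu)\psi_0=0$, and $\|\psi-\psi_0\|_{H^1}=o(k)$ by (4). Applying (a) to $h=k^{-1}\partial_i\psi_0$ proves (c).

*(d) We have $\Pi'\partial_iy\to0$.*

The function $x_i\phi$ lies in $D(A)$, and
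$$(\mu'-A)(x_i\phi)=2\partial_i\phi+P(x_i\phi)-x_iP\phi.$$
Put $\theta=\Pi'(x_i\phi)\in D(A)$. Since $\Pi'$ commutes with $A$,
$$\|\theta\|=O(1),\qquad\|\theta\|_{H^1}=O(k),\qquad(\Delta+\mu')\theta=2\Pi'\partial_i\phi+O(1).$$
By (c), $\Pi'\partial_i\phi=\delta\,\Pi'\partial_iy+o(k)$. As $\|\partial_iy\|=O(1)$, it follows that
$$\langle\partial_iy,(\Delta+\mu')\theta\rangle=2\delta\|\Pi'\partial_iy\|^2+o(k). \tag{14}$$

On the other hand, $(\Delta+\mu')y=\psi+r$. Since $y\in H_0^2$ and $\theta\in H_0^1$, integration by parts produces no boundary terms:
$$\begin{aligned}\langle\partial_iy,(\Delta+\mu')\theta\rangle&=-\langle(\Delta+\mu')y,\partial_i\theta\rangle\\&=\langle\Pi'\partial_i\psi,\theta\rangle-\langle r,\partial_i\theta\rangle=o(k).\end{aligned}$$
The first equality holds for $y\in C_c^\infty$ and extends by density. Together with (14) and $|\delta|\ge ck$, this proves (d).

*(e) The contradiction.*

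Split $\partial_iy\in H_0^1$ as $\Pi\partial_iy+\Pi'\partial_iy$. Both parts lie in $H_0^1$, so
$$\langle\Delta y,\phi\rangle=\sum_{i=1}^d\Big(\langle\Lambda\partial_iy,\mathcal C_i^*\phi\rangle-\langle\Pi'\partial_iy,\partial_i\phi\rangle\Big).$$
The vectors $\Lambda\partial_iy$ and $\partial_i\phi$ are $O(k)$. By (11) and (d), the vectors $\mathcal C_i^*\phi$ and $\Pi'\partial_iy$ tend to zero. Thus $\langle\Delta y,\phi\rangle=o(k)$, contradicting (13).

**Step 3: $M:=W^\perp$ is zero.** By Step 2, $\Pi'$ has finite rank and its range lies in $H_0^1$.

Take any $S=I+X\in\mathcal S$. Since $S\Pi$ has range in $W$, every $g\in M$ satisfies $\Pi S^*g=0$. Equivalently,
$$g=\Pi'S^*g-X^*g.$$
The operator on the right is compact and has range in $H_0^1$. Hence $M$ is finite-dimensional and $M\subset H_0^1$.

We next show that $M\subset H_0^2$. Let $g\in M$ and $w\in\Pi\mathcal E$. By (9),
$$0=\langle Y_iAw,g\rangle=-\langle\Lambda w,S_0^*\partial_ig\rangle+\langle X_iAw,g\rangle.$$
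By (7), and because $g\in H_0^1$,
$$\langle X_iAw,g\rangle=\langle R_iw-QX_iw,g\rangle+\langle\nabla X_iw,\nabla g\rangle.$$
The right-hand side is bounded by $C\|w\|\|g\|_{H^1}$. Therefore $\Pi S_0^*\partial_ig\in D(\Lambda)=H_0^1$. The operators $\Pi'$ and $X_0^*$ also have range in $H_0^1$, so
$$\partial_ig=\Pi S_0^*\partial_ig+\Pi'S_0^*\partial_ig-X_0^*\partial_ig\in H_0^1.$$
This holds for every $i$. Hence $\tilde g\in H^2(\mathbb R^d)$, and $g\in H_0^2$.

For $h\in E_\mu$ with $\mu\in J$, we can now write $\langle h,L'g\rangle=-\mu\langle h,g\rangle=0$. So $L'$ maps the finite-dimensional space $M\subset H_0^2$ into itself. If $M\ne\{0\}$, its complexification contains an eigenvector of $L'$, contrary to (F). ∎

## 6. Proof of Theorem 1

The last assertion of the theorem is Lemma 4.

**Sufficiency of (F).** Choose $S=I+X\in\mathcal S$ with $\dim\ker S$ minimal. Set $E'_\mu=E_\mu\cap H^1$. The space $\mathcal Y$ of Lemma 9 then satisfies $S+\mathcal Y\subset\mathcal S$.

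Suppose $\ker S\ne\{0\}$. By Lemma 9 and the density statement in Lemma 5, there is a nonempty $J$ for which $W=\overline{\sum_{\mu\in J}E_\mu}$ is a proper subspace and $\Pi'|_W$ is compact. This contradicts Proposition 10. So $S$ is injective, and hence invertible.

Put $T=S^{-1}=I-\mathcal K$. Then $\mathcal K=XT=TX$, which shows that $\mathcal K\in\mathcal X$. Let $K=\gamma\mathcal K$.

It remains to identify the domain. For $w\in\mathcal E$ we have $LSw=-SAw$, that is,
$$\Delta Xw=(P-Q)w-QXw-XAw.$$
Since $\Lambda X^*$ is bounded, $\|XAw\|\le C\|\Lambda w\|$. By density,
$$\Delta Xw\in H\ \text{ for all }w\in H_0^1,\qquad LSw=-SAw\ \text{ for all }w\in D(A). \tag{15}$$

Let $u\in H$ and $w=Tu=u-\mathcal Ku$. Since $\mathcal Ku\in H^1$, the conditions $u\in H^1$ and $\gamma u=Ku$ are together equivalent to $w\in H_0^1$. In that case $u=w+Xw$, so (15) shows that $\Delta u\in H$ if and only if $\Delta w\in H$. Thus $T\,D(L_K)=D(A)$. The second part of (15) gives $TL_K=-AT$, which is (3).

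**Necessity of (F).** Suppose $0\ne z\in H_0^2$ and $L'z=sz$. For every feedback $K$ and every $u\in D(L_K)$, we have $\langle(L_K-\bar s)u,z\rangle=0$. So $\bar s$ belongs to the spectrum of $L_K$ for every $K$. For large $\lambda$, it does not belong to the spectrum of $\Delta_D-\lambda$. Hence (3) fails for $P=-\lambda$. ∎

## 7. Control from part of the boundary

Here $\Omega$ is smooth and connected. Put $U=L^2(\Gamma)$ and $D=D(\Delta_D)=H^2\cap H_0^1$. Let $\mathcal D$ consist of those $u\in H$ with $\Delta u\in H$ for which some $b\in U$ satisfies
$$\langle u,\Delta v\rangle=\langle\Delta u,v\rangle+\langle b,\partial_\nu v\rangle_U\qquad\text{for all }v\in D. \tag{16}$$
The function $b$ is unique, and we denote it by $\gamma u$. The closed-loop operator $L_K=\Delta+q$ has domain $\{u\in\mathcal D:\gamma u=Ku\}$. As $q$ is real, $L'=L$.

We use the classical unique continuation property for bounded potentials:
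$$z\in D,\quad s\in\mathbb C,\quad Lz=sz,\quad\partial_\nu z|_\Gamma=0\quad\Longrightarrow\quad z=0. \tag{17}$$

### Proof of Theorem 2

**High frequencies.** By (H), the functional
$$\big((\Delta+k^2)v,-\partial_\nu v\big)\longmapsto\langle f,v\rangle,\qquad v\in D,$$
defined on a subspace of $H\times U$, has norm at most $C\|f\|/k$. Its Riesz representative defines a linear map $G_k:H\to\mathcal D$ with
$$(\Delta+k^2)G_kf=f,\qquad\|G_kf\|+\|\gamma G_kf\|_U\le C_0\|f\|/k.$$
Lemma 7 applies to these maps.

**Low frequencies.** For $s\in\mathbb R$, define $\mathcal B_s:H\times U\to D'$ through its adjoint
$$\mathcal B_s^*v=\big((L+s)v,-\partial_\nu v\big),\qquad v\in D.$$
The elliptic estimate and Rellich's theorem show that $\mathcal B_s^*$ has closed range. It is injective by (17). Thus $\mathcal B_s$ has the right inverse $\mathcal B_s^*(\mathcal B_s\mathcal B_s^*)^{-1}$, which is real-analytic in $s$. For $f\in H$, the equation $\mathcal B_s(u,b)=f$ means precisely that $u\in\mathcal D$, $\gamma u=b$ and $(L+s)u=f$.

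**The transformation.** Set $V=q$ and $R=p-q$. Define $X=G_{k_j}Z_j$ on the windows covered by Lemma 7. On each remaining eigenspace $H_\mu$, define $(X\phi,\gamma X\phi)$ by applying the above right inverse of $\mathcal B_\mu$ to $R\phi$. Put $F=\gamma X$ on $\mathcal E$.

The norms of $X\Theta_j$ and $F\Theta_j$ are $O(1/j)$, hence square summable. By Cauchy–Schwarz, the series $\sum X\Theta_j$ and $\sum F\Theta_j$ converge in operator norm. So $X$ and $F$ extend to compact operators. With $S=I+X$, passing to the limit in (16) gives
$$Sw\in\mathcal D,\qquad\gamma Sw=Fw,\qquad LSw=-SAw\qquad(w\in D). \tag{18}$$

**It suffices to make $S$ invertible.** Suppose it is, and put $T=S^{-1}$ and $K=FT$. By (18), $L_K$ extends $-SAS^{-1}$. Since $-SAS^{-1}-s$ is onto for $s>0$, the two operators coincide if $L_K-s$ is injective for some $s>0$.

If this fails, there are unit vectors $u_s\in D(L_K)$ with $Lu_s=su_s$ and $s\to\infty$. Testing against $C_c^\infty$ shows that $u_s\rightharpoonup0$, so $Ku_s\to0$. The functions $v_s=(s-\Delta_D)^{-1}u_s$ are bounded in $D$ and tend to zero in $H$. But (16) then gives
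$$1=\langle qu_s,v_s\rangle-\langle Ku_s,\partial_\nu v_s\rangle_U\longrightarrow0,$$
a contradiction. Thus (3) holds whenever $S$ is invertible.

**Case (a).** Let $E'_\mu=\{h\in\mathcal D:(L+\mu)h=0\}$. For $h\in E'_\mu$ and $\phi\in H_\mu$, adding $h\otimes\phi$ to $S$ and $(\gamma h)\otimes\phi$ to $F$ preserves (18). Among finite sums of such modifications, choose one that minimizes the dimension of $N=\ker S$.

Suppose $N\ne\{0\}$. Then $M=\ker S^*$ is nonzero and finite-dimensional. Fix $\mu$ with $H_\mu\not\perp N$. By Lemma 9, $M\perp E'_\mu$.

For $g\in M$, the pair $(g,0)$ therefore lies in $(\ker\mathcal B_\mu)^\perp=\operatorname{Ran}\mathcal B_\mu^*$. So there is a unique $z\in D$ with
$$(L+\mu)z=g,\qquad\partial_\nu z|_\Gamma=0.$$
For $\phi\in H_{\mu'}$, (16) and (18) give
$$0=\langle S\phi,g\rangle=(\mu-\mu')\langle S\phi,z\rangle.$$
Hence $S^*z\in H_\mu$. Also $S^*z\perp N$, while $H_\mu$ is a line that is not orthogonal to $N$. So $S^*z=0$.

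Thus $g\mapsto z$ is an injective linear map of $M$ into itself. An eigenvector of its complexification contradicts (17). So $N=\{0\}$, and $S$ is invertible.

**Case (b).** Adding $\lambda$ to both potentials, we may take the target potential to be $q$ and the plant potential to be $q+\lambda$. Then $A$ is independent of $\lambda$, while $V=q+\lambda$ and $R=-\lambda I$.

Fix $\ell>0$, and use the same threshold in Lemma 7 for all $|\lambda|<\ell$. The Neumann series in that lemma and the sum over windows converge uniformly on this complex disk. The finitely many low-frequency terms are real-analytic in $\lambda$. Hence $S(\lambda)-I$ extends to a holomorphic compact-valued function on a connected neighborhood of $(-\ell,\ell)$.

Since $S(0)=I$, the analytic Fredholm theorem shows that $S(\lambda)$ is invertible for all but finitely many $\lambda\in[-\ell/2,\ell/2]$. As $\ell$ is arbitrary, the set of $\lambda$ for which no pair $(T,K)$ exists is locally finite. ∎

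### Proof of Proposition 3

For $m\ge1$, let $y_m>0$ be the normalized first Dirichlet eigenfunction on $(1,3)$ of
$$-y''+(m^2-\tfrac14)r^{-2}y=\mu_my.$$
Then $\phi_m=(\pi r)^{-1/2}y_m(r)\cos m\vartheta$ is a unit eigenfunction of $-\Delta_D$ with eigenvalue $\mu_m$.

A test function supported in $[2,3]$ gives $\mu_m\le m^2/4+C$. For large $m$ it follows that $y_m''\ge(m/3)^2y_m$ on $[1,3/2]$. On that interval,
$$y_m(r)\ge y_m'(1)\,\frac3m\sinh\frac{m(r-1)}3.$$
Since $y_m$ has norm one, $\|\partial_\nu\phi_m\|_U\le Ce^{-cm}$ for some absolute constant $c>0$.

Suppose $L_K=S(\Delta_D-\lambda)S^{-1}$, with $K$ bounded and $S$ invertible. Apply (16) with $u=Sw$ and $v=\phi_m$:
$$\big\langle(\Delta_D+\mu_m-\lambda)w,\,S^*\phi_m\big\rangle=-\langle KSw,\partial_\nu\phi_m\rangle_U\qquad(w\in D).$$
Therefore $S^*\phi_m\in D$ and $\|(\Delta_D+\mu_m-\lambda)S^*\phi_m\|\le C'e^{-cm}$. The norms $\|S^*\phi_m\|$ are bounded below. So, for all large $m$,
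$$\operatorname{dist}\big(\mu_m-\lambda,\ \sigma(-\Delta_D)\big)\le e^{-cm/2}. \tag{19}$$

Fix $\ell>0$. By Weyl's law, there are $O(m^2)$ eigenvalues below $\mu_m+\ell+1$. For a given $m$, the set of $\lambda\in[-\ell,\ell]$ satisfying (19) thus has measure $O(m^2e^{-cm/2})$. By the Borel–Cantelli lemma, the set of $\lambda$ satisfying (19) for all large $m$ has measure zero. ∎
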